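\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RP}{{\bf RP}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\bf F}}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\ini}{\operatorname{in}}

\begin{document}

\title{On the dimension of $r$-neighborly embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every fixed $k$, the least dimension of a Euclidean space
containing a stably $r$-neighborly $k$-dimensional submanifold is
$2^kr+O(r^{1-1/k})$. Vassiliev's lower bound was about $2kr$, for $k$ a power
of 2. Without stability the answer is much smaller: every $k$-manifold has an
$r$-neighborly embedding in $\R^{(3k+2)r}$. This solves a problem of Perles up
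to a constant factor.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a smooth manifold of dimension $k\ge1$ without boundary, $r$
is a positive integer, and $d(r)$ is its binary digit sum.
\medskip

{\sc Definition.} Call a smooth embedding $f:M\to\R^N$ {\it $r$-neighborly} if,
for each $r$-point set $S\subset M$, some affine function vanishes on $f(S)$
and is positive on $f(M\sm S)$. Call it {\it stably $r$-neighborly} if this
holds for all embeddings near $f$ in the Whitney $C^\infty$-topology. Call it
{\it finitely $r$-neighborly} if, for each such $S$ and each finite
$X\supset S$, some affine function vanishes on $f(S)$ and is positive on
$f(X\sm S)$.
\medskip

The last condition says that the finite subsets of $f(M)$ are vertex sets of
$r$-neighborly polytopes. Let
$$\delta_0(M,r)\le\delta(M,r)\le\Delta(M,r)$$
be the least $N$ for which there is a finitely $r$-neighborly, an
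$r$-neighborly, and a stably $r$-neighborly embedding, respectively. Write
$\delta_0(k,r)$ and $\delta(k,r)$ for the maxima over connected $M$.
\medskip

Perles asked for the value of $\delta$. Kalai and Wigderson \cite{KW} gave an
upper bound of order $kr^2$ for $\delta(\R^k,r)$. Vassiliev \cite{V} proved that
\begin{equation}
\label{vas} \Delta(\R^k,r)\ge 2kr-(k-1)d(r)\quad\mbox{if $k$ is a power of 2,}
\end{equation}
and conjectured the same for $\delta$. (He defines stability by the
$C^2$-topology, but his Theorem 1! gives (\ref{vas}) for our definition too.
The $C^2$ version of $\Delta$ is infinite for $r\ge2$, see \S\,5.1.) As far as
we know, these are the best previous estimates.

Our first result determines the asymptotics of $\Delta(\R^k,r)$ for every $k$.
\medskip

{\sc Theorem 1.} {\it If $m\ge0$ and $r\ge\binom{k+m}{k}$, then for every $M$
\begin{equation}
\label{low} \Delta(M,r)\ge\binom{k+2m+1}{k}.
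\end{equation}
On the other hand, for all $k$ and $r$,
\begin{equation}
\label{up} \Delta(\R^k,r)\le 2^kr+2^{k-1}(k+1)\lceil r^{1/k}\rceil^{k-1}.
\end{equation}
Hence $\Delta(\R^k,r)=2^kr+O(r^{1-1/k})$ for fixed $k$ and $r\to\infty$.}
\medskip

The gain over (\ref{vas}) is not confined to large $r$. For instance,
$\Delta(M,k+1)\ge\binom{k+3}{3}$, whereas (\ref{vas}) is then of order $k^2$.
The exponential coefficient is caused entirely by stability:
\medskip

{\sc Theorem 2.} {\it For every $M$ and $r$,}
$$\delta(M,r)\le(3k+2)r,\qquad \delta_0(M,r)\le(2k+2)r.$$

Lower bounds without stability come from regular maps. A continuous map to a
vector space is {\it $n$-regular} if it takes any $n$ distinct points to
linearly independent vectors. The first bound below is essentially that of
\cite{BRS}. The last one is a direct consequence of a theorem of Chisholm
\cite{Ch}, and it confirms Vassiliev's conjecture for $\R^k$.
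\medskip

{\sc Proposition 1.} {\it 1. Always $\delta_0(M,r)\ge(k+1)r$ and
$\delta_0(k,r)\ge(2k+1-d(k))r$.

2. If $k$ is a power of 2, then $\delta_0(M,r)\ge2kr-(k-1)d(r)$.}
\medskip

Thus $\delta(M,r)$ has order $kr$ for every $M$, uniformly in $k$ and $r$.
Moreover,
$$\delta_0(k,r)=(2k+O(\log k))\,r,\qquad \delta(\R^2,r)=4r+O(\sqrt r).$$

An extension of Chisholm's theorem to all $k$ was claimed in \cite{BLZ}. The
proof turned out to be invalid, and \cite{BCCLZ} replaced the claim by weaker
bounds. When $r$ is a power of 2, we recover the estimate $2kr-k$ for all $k$,
up to logarithmic corrections.
\medskip

{\sc Theorem 3.} {\it If $r$ is a power of 2, then for every $M$ of any
dimension $k$}
$$\delta_0(M,r)\ge(2r-1)\left(k-4(\log_2k)^2-4\log_2r-3\right).$$

The proof gives the same lower bound on $N$ for any $2r$-regular map
$\R^k\to\R^{N+1}$.

\section{Algebraic lemmas}

{\sc Notation.} Put $R=\R[x_1,\dots,x_k]$ and $\m=(x_1,\dots,x_k)$. For an
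ideal $I$ of a polynomial ring, $\col I$ is its codimension and $\ini I$ is its
initial ideal in a fixed monomial order, so that $\col\ini I=\col I$. The {\it
rank} of a linear functional $\lambda$ on $R$ is the rank of the bilinear form
$\lambda(fg)$.
\medskip

{\sc Lemma 1.} {\it There is a set $S\subset\R^k$ of $\binom{k+m}{k}$ points
such that every nonnegative polynomial of degree at most $2m+1$ vanishing on
$S$ is zero.}
\medskip

{\it Proof.} We use nodes of the kind found in the Gaussian cubature formulae
of \cite{BSX}. Let $n=k+m$, and let $\sigma:\R^k\to\R^k$ be given by the
elementary symmetric functions. Let $S$ consist of the points $\sigma(t)$ with
integer $1\le t_1<\dots<t_k\le n$. If $T$ is a polynomial as in the lemma, then
$$T(\sigma(t))\prod_{i<j}(t_i-t_j)^2$$
is nonnegative, vanishes on $\{1,\dots,n\}^k$, and has degree at most $2n-1$ in
each variable. A nonnegative polynomial in one variable of degree less than
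$2n$ with $n$ real zeros is zero. Applying this to each variable in turn, we
get $T\circ\sigma=0$. The image of $\sigma$ has interior points, so $T=0$.
\quad $\Box$
\medskip

{\sc Lemma 2.} {\it For all $p$ and $n$, the algebraic cone of functionals of
rank at most $n$ vanishing on $\m^p$ has dimension at most $2^{k-1}n$.}
\medskip

{\it Proof.} We refine the usual description of the tangent spaces to
catalecticant varieties (see \cite{IK}). Put $z=x_k$ and $R'=R/(z)$. For an
ideal $K\subset R$, let $K_i$ be the image of $(K:z^i)$ in $R'$. If $K$
contains a power of $z$, then filtering $R/K$ by powers of $z$ gives
\begin{equation}
\label{slice} \col K=\sum_{i\ge0}\col K_i.
\end{equation}
For every ideal $I\subset R'$ we have
\begin{equation}
\label{square} \col I^2\le2^{k-1}\col I.
\end{equation}
Indeed, if $x^{\lfloor b/2\rfloor}\in\ini I$ then $x^b\in\ini(I^2)$, and the
map $b\mapsto\lfloor b/2\rfloor$ on exponent vectors is $2^{k-1}$-to-one.

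Split the cone into finitely many smooth manifolds, on each of which all the
forms $\lambda(z^ifg)$, $i\ge0$, have constant rank. Let $\lambda_t$ be a
smooth curve in one of them, and let $J$ be the kernel of the form
$\lambda_0(fg)$. It is an ideal with $\col J\le n$, and the kernel of
$\lambda_0(z^ifg)$ is $(J:z^i)$.

Take $f,g\in(J:z^i)$. By constancy of rank, $f$ extends to a smooth family
$f_t$ in the kernels of the forms $\lambda_t(z^i\,\cdot\,\cdot)$.
Differentiating $\lambda_t(z^if_tg)=0$ at $t=0$, we get
$$\dot\lambda(z^ifg)=-\lambda_0(z^i\dot fg)=0.$$
So every tangent vector at $\lambda_0$ vanishes on the ideal
$K=\sum_iz^i(J:z^i)^2$, which contains $z^p$. Since $K_i\supset J_i^2$,
(\ref{slice}) and (\ref{square}) give
$$\col K\le\sum_i\col J_i^2\le2^{k-1}\sum_i\col J_i\le2^{k-1}n.\quad\Box$$

{\sc Lemma 3.} {\it Let $N$ be the right-hand side of (\ref{up}). There is a
polynomial map $f=(f_1,\dots,f_N):\R^k\to\R^N$, immersive at $0$, such that
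$$\langle f_1,\dots,f_N\rangle+\m I^2=R$$
for every ideal $I\supset\m^r$ with $\col I\le r$.}
\medskip

{\it Proof.} Put $s=\lceil r^{1/k}\rceil$, and consider the exponent vectors
$b$ of the minimal monomial generators of $\ini I$. A line parallel to a
coordinate axis contains at most one of them. So at most $s^{k-1}$ have all
coordinates less than $s$. If $b_i\ge s$, then the line through $b$ parallel to
the $i$-th axis contains at least $s$ exponents of monomials outside $\ini I$.
For each $i$ there are at most $r/s\le s^{k-1}$ such lines. Therefore
$$\col\m I\le\col(\m\ini I)\le r+(k+1)s^{k-1}.$$

A functional vanishing on $\m I^2$ vanishes on $\m^{2r+1}$, and its bilinear
form makes $I$ orthogonal to $\m I$. Its rank is thus at most
$\col I+\col\m I\le n$, where $n=2r+(k+1)s^{k-1}$. By Lemma 2, the functionals
of rank at most $n$ vanishing on $\m^{2r+1}$ form a cone of dimension at most
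$2^{k-1}n=N$. So no nonzero element of this cone annihilates $N$ generic
polynomials $f_1,\dots,f_N$. This proves the displayed equality. The cone also
contains the directional derivatives at $0$, which have rank 2, so $f$ is
immersive there. \quad $\Box$

\section{A transversality lemma}

Fix $q\ge0$, and consider smooth functions $h_0,\dots,h_k$, $g_1,\dots,g_k$,
$u_1,\dots,u_q$ on $M$. Put $g_0=1$ and $h=(h_0,\dots,h_k)$. Let $V$ be the
span of the functions
\begin{equation}
\label{fun} g_jh_j^i\ \ (0\le j\le k,\ 0\le i<2r),\qquad
\sum_{j=0}^kg_jh_j^{2r},\qquad u_1,\dots,u_q.
\end{equation}
The use of powers of several scalar functions is the ``continuous hashing'' of
\cite{KW}. Here the $h_j$ are generic and nonlinear, and they carry generic
weights $g_j$. This allows us to use only $k+1$ of them.
\medskip

{\sc Definition.} For $x\in M$, put $K_x=\ker dh_x$ and $c_x=\dim K_x$. Let
$\D_x$ be the space of linear functionals on 2-jets at $x$ that annihilate
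every function whose 1-jet at $x$ is zero and whose Hessian is zero on $K_x$.
Let $\operatorname{ev}_x\in\D_x$ be evaluation at $x$.
\medskip

Thus $\dim\D_x=1+k+c_x(c_x+1)/2$.
\medskip

{\sc Lemma 4.} {\it The functions can be chosen with the following properties.

1. The map $h$ is proper, $(h,g_1,\dots,g_k)$ is an embedding, $1\le g_j\le2$,
and $|u_l|\le1$.

2. Let $Z\subset M$ be a finite set on which each $h_j$ takes at most $r$
values, and let $S\subset Z$ satisfy $k|S|\le q$. Then no nonzero element of
$\bigoplus_{x\in S}\D_x\oplus\bigoplus_{x\in Z\sm S}\R\operatorname{ev}_x$
annihilates $V$.}
\medskip

{\it Proof.} By Whitney's theorem, property 1 holds on a nonempty open set in
the Whitney $C^\infty$-topology. By the Baire property, it suffices to show
that property 2 holds on a residual set.

Suppose that a nonzero $\lambda=\sum\lambda_x$ annihilates $V$. Discarding
points, we may assume that all $\lambda_x\ne0$. Put $L=|Z|$, and let $\pi_j$ be
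the partition of $Z$ by the values of $h_j$. For a block $B\in\pi_j$, choose a
polynomial $\phi$ of degree less than $2r$ that equals 1 on $h_j(B)$, equals 0
on $h_j(Z\sm B)$, and has zero derivative on $h_j(Z)$. Near $x\in Z$, the
function $g_j\phi(h_j)$ differs from $\phi(h_j(x))g_j$ by a multiple of
$(h_j-h_j(x))^2$, and $\D_x$ annihilates such multiples. Hence
\begin{equation}
\label{block} \sum_{x\in B}\lambda_x(g_j)=0\quad(0\le j\le k,\ B\in\pi_j),
\qquad\lambda(u_l)=0\quad(1\le l\le q).
\end{equation}

Fix $L$, the partitions, the subset $S$ and the numbers $c_x$ for $x\in S$, and
put $\gamma=\sum_{x\in S}c_x(c_x+1)$. We estimate the codimension of the set of
$L$-fold 2-jets of $(h,g,u)$ for which such a $\lambda$ exists.

The partitions and the numbers $c_x$ impose $\sum_j(L-|\pi_j|)+\gamma$
conditions on the jets of $h$. Given these jets, the equations (\ref{block})
with $j=0$ are $|\pi_0|$ independent linear conditions on $\lambda$. So, up to
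a scalar factor, $\lambda$ depends on
$$L+k|S|+\gamma/2-|\pi_0|-1$$
parameters. Given $\lambda$, the other equations (\ref{block}) are
$\sum_{j\ge1}|\pi_j|+q$ independent linear conditions on the jets of $g$ and
$u$, because all $\lambda_x$ are nonzero. The codimension is therefore at least
$$(k+1)L+\gamma+q-(L+k|S|+\gamma/2-1)\ge kL+1.$$
In local coordinates the set is semialgebraic, so it is a countable union of
submanifolds of codimension greater than $\dim M^L$. By the multijet
transversality theorem \cite[Theorem II.4.13]{GG}, a residual set of maps
avoids it. There are only countably many choices of the fixed data.
\quad $\Box$

\section{A topological estimate}

This section is needed only for Theorem 3. As in Davis's nonimmersion theorem
for projective spaces \cite{Da}, a complex-oriented cohomology theory is used
to detect even binomial coefficients.
\medskip

{\sc Convention and notation.} Let $G=\Z_2^n$. Identify its character group
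with $\F_2^n$, with basis $e_1,\dots,e_n$, and put
$\Gamma_i=\langle e_1,\dots,e_i\rangle$. Let $E$ be Morava $E$-theory of height
$n$ with residue field $\bar\F_2$. Its 2-series $[2](T)$ has Weierstrass degree
$2^n$. Let $x_\chi\in A=E^0(BG)$ be the Euler class of the complex character
$\chi$, and write $x_i=x_{e_i}$. The class $x_{\chi+\psi}$ is the formal group
sum of $x_\chi$ and $x_\psi$. We use two known facts.

(a) The ring $E^*(BG)$ lies in even degrees, and
$A=E^0[[x_1,\dots,x_n]]/([2](x_1),\dots,[2](x_n))$; see \cite[\S\,5]{HKR}.

(b) Let $J\subset A$ be generated by the coefficients of the remainder of
$[2](T)$ on division by $\prod_\chi(T-x_\chi)$. Then $D=A/J$ is a regular local
ring, finite and flat over $E^0$, with regular parameters $x_1,\dots,x_n$; see
\cite[Proposition 4.3]{Dr}.

Put
$$y=x_n,\qquad V_i=\prod_{\chi\in e_i+\Gamma_{i-1}}x_\chi,\qquad
\theta=V_1\cdots V_n=\prod_{\chi\ne0}x_\chi.$$
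In $\operatorname{gr}D=\bar\F_2[\xi_1,\dots,\xi_n]$, the leading form of
$x_\chi$ is $\chi\cdot\xi$. So the $x_\chi$ with $\chi\ne0$ are pairwise
non-associate primes of the factorial ring $D$. The leading form of $V_i$ is
$\Pi_{i-1}(\xi_i)$, where $\Pi_i(T)=\prod_{\chi\in\Gamma_i}(T+\chi\cdot\xi)$ is
an additive polynomial. These $n$ forms have no common nonzero root. Hence they
are a regular sequence, and so are $V_1,\dots,V_n$.

In $D[[T]]$, the series $[2](T)$ is a unit times $\prod_\chi(T-x_\chi)$. The
linear terms give
\begin{equation}
\label{two} 2=\mbox{unit}\cdot\theta\quad\mbox{in }D.
\end{equation}

{\sc Lemma 5.} {\it Let $W_1,\dots,W_n,W$ be complex representations of $G$,
with Euler classes $e(W_i)=V_i^b$, $b\ge1$. If $X=\prod S(W_i)$ has a nowhere
zero equivariant map to $W$, then $\theta^{n-1}e(W)\in(V_1^b,\dots,V_n^b)D$.}
\medskip

{\it Proof.} First we show that $\theta J=0$. The remainder in (b) has degree
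less than $2^n$ and vanishes at every $x_\chi$. So $J$ is annihilated by the
Vandermonde determinant of the $x_\chi$, which is a unit times a power of
$\theta$. The ring $A$ is reduced: it is a tensor power of $E^0[T]/(w)$, where
the Weierstrass polynomial $w$ of $[2](T)$ has simple roots in the domain
$D\supset E^0$. Hence $\theta J=0$.

The higher Koszul homology of $(V_1^b,\dots,V_n^b)$ on $D$ is zero. The higher
Koszul homology on $A$ is therefore a quotient of that on $J$, and $\theta$
annihilates it.

The mapping cone of $S^0\to S^{W_i}$ is equivalent to $\Sigma S(W_i)_+$. Smash
these $n$ cones together and filter the result $\Sigma^nX_+$ by the number of
cone coordinates. This gives a spectral sequence of $A$-modules with columns
$0,\dots,n$, converging to the Borel $E$-cohomology of $X$. By the Thom
isomorphism, its first term is the Koszul complex on $E^*(BG)$. The edge map of
the last column is the natural map
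$$A/(V_1^b,\dots,V_n^b)\to E^0(EG\times_GX).$$
The differentials $d_2,\dots,d_n$ entering this column start from subquotients
of higher Koszul homology. So $\theta^{n-1}$ annihilates the kernel of the edge
map. By assumption, $e(W)$ lies in this kernel. \quad $\Box$
\medskip

{\sc Lemma 6.} {\it Let $a\ge1$ and $\ell=(a-1)(2^n-1)+2^{n-1}-1$. Let $\nu$ be
the 2-adic valuation of
$$C=\prod_{j=0}^{n-2}\binom{2^j(2a-1)-1}{a-1}.$$
If $c\ge a+\nu$, then $y^\ell\notin(V_1^c,\dots,V_n^c)D$.}
\medskip

{\it Proof.} For $0\le i<n$, put $z_i=\prod_{\chi\in e_n+\Gamma_i}x_\chi$. For
$1\le i<n$, write $z_i=z_{i-1}z'_{i-1}$ and put $t_i=z_{i-1}-z'_{i-1}$. Then
\begin{equation}
\label{rec} z_0=y,\qquad z_i=z_{i-1}(z_{i-1}-t_i),\qquad t_n:=z_{n-1}=V_n.
\end{equation}
For $\psi\in e_i+\Gamma_{i-1}$, translation by $\psi$ matches the factors of
$z_{i-1}$ with those of $z'_{i-1}$. So $x_\psi$ divides $t_i$, and hence $V_i$
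divides $t_i$. The leading form of $t_i$ is
$\Pi_{i-1}(\xi_n)-\Pi_{i-1}(\xi_n+\xi_i)=\Pi_{i-1}(\xi_i)$. Thus $t_i$ is a
unit times $V_i$.

Now read (\ref{rec}) in the polynomial ring $\Z[t_1,\dots,t_{n-1},y]$, with
$\deg y=1$ and $\deg t_i=2^{i-1}$. Since $t_n$ is monic in $y$, there is a
unique homogeneous expansion
\begin{equation}
\label{exp} y^\ell=\sum C_{\alpha,j}\,t_1^{\alpha_1}\cdots t_n^{\alpha_n}y^j,
\qquad C_{\alpha,j}\in\Z,\quad j<2^{n-1}.
\end{equation}
The coefficient of $(t_1\cdots t_n)^{a-1}y^{2^{n-1}-1}$ here equals the
coefficient of $(t_1\cdots t_{n-1})^{a-1}y^{-1}$ in the Laurent expansion of
$y^\ell z_{n-1}^{-a}$ at $y=\infty$. The coefficient of $t_i^{a-1}$ in
$z_i^{-\beta}$ is
$$\binom{\beta+a-2}{a-1}z_{i-1}^{-(2\beta+a-1)}.$$
Apply this for $i=n-1,\dots,1$, starting from $\beta=a$. The number $\beta+a-1$
doubles at each step, and the final value of $\beta$ is $\ell+1$. So the
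coefficient in question is $C$.

Return to $D$, and work modulo $(t_1^c,\dots,t_n^c)$. The associated graded
ring of this quotient is $\bar\F_2[\xi]$ modulo the leading forms of the
$t_i^c$, since these are a regular sequence. In it, the leading forms of the
monomials $t^\alpha y^j$ with all $\alpha_i<c$ and $j<2^{n-1}$ are a basis.

By (\ref{two}), a term of (\ref{exp}) whose coefficient has valuation $\mu$ is
a unit times $(t_1\cdots t_n)^\mu t^\alpha y^j$. It has order
$\ell+\mu(2^n-1)$. Discard the terms in which some exponent $\alpha_i+\mu$
reaches $c$. The term with coefficient $C$ remains. The remaining terms with
least $\mu$ have distinct basis elements as leading forms, up to nonzero
scalars, so they do not cancel. \quad $\Box$

\section{Proof of main theorems}

\subsection{Proof of Proposition 1.}

If $f$ is finitely $r$-neighborly, then $\hat f=(1,f):M\to\R^{N+1}$ is
$(2r+1)$-regular. Indeed, in an affine dependence among $2r+1$ points both
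signs occur, and one of them occurs at most $r$ times. Some affine function
vanishes at the points with that sign and is positive at those with the other
sign, which is a contradiction.

Chisholm's theorem \cite[Theorem 2]{Ch} says that, for $k$ a power of 2, an
$n$-regular map $\R^k\to\R^{N+1}$ requires $N+1\ge k(n-d(n))+d(n)$. Taking
$n=2r+1$ gives statement 2.

For statement 1, suppose that $M$ contains $r$ disjoint copies of a compact
$k$-manifold $K$ with boundary, and a point $x_0$ outside them. Assume that the
dual Stiefel--Whitney class $\bar w_l(TK)$ is nonzero. Over $K^r$ consider the
bundle $\xi=\R\oplus\bigoplus_{i=1}^r(TK\oplus\R)$. Send its unit vector
$(c_0;v_1,c_1;\dots;v_r,c_r)$ to
$$c_0\hat f(x_0)+\sum_i\Bigl((|v_i|+c_i)\hat f(\exp\e v_i)
-(|v_i|-c_i)\hat f(\exp(-\e v_i))\Bigr).$$
This map is odd, and for small $\e$ it is nowhere zero by regularity. So the
tautological class $\tau\in H^1(P(\xi),\Z_2)$ satisfies $\tau^{N+1}=0$. But the
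fibre integral of $\tau^{(k+1)r+lr}$ is $\bar w_{lr}(\xi)\ne0$. Hence
$N\ge(k+1+l)r$.

For any $M$ we can take a ball as $K$, with $l=0$. Next let $P$ be the product
of the spaces $\RP^{2^i}$, where $k=\sum2^i$ is the binary expansion. Then
$\bar w_{k-d(k)}(TP)\ne0$, see \cite{MS}. This class stays nonzero on the
complement $K$ of an open ball in $P$, since its degree is less than $k$. The
connected sum of $r$ copies of $P$ gives the bound for $\delta_0(k,r)$.
\quad $\Box$
\medskip

{\sc Remark.} Any embedding can be $C^2$-approximated by embeddings that are
quadratic in a small coordinate ball. These map a segment into a plane, so they
are not 2-neighborly. This is why we define stability by the
$C^\infty$-topology.

\subsection{Proof of Theorem 1.}

{\it The lower bound.} Suppose that $N<\binom{k+2m+1}{k}$, and fix a chart on
$M$. After an arbitrarily small perturbation of an embedding $f$, the Taylor
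polynomials of degree $2m+1$ of $1,f_1,\dots,f_N$ at the origin are linearly
independent. We show that $f$ is then not $r$-neighborly.

Otherwise, take $S$ from Lemma 1. For small $\e$ there is an affine function
$v_\e$ of norm 1 such that $v_\e\circ f$ is nonnegative and vanishes on $\e S$.
Uniformly for $x$ in a compact set,
$$v_\e(f(\e x))=T_\e(x)+O(\e^{2m+2}),$$
where $T_\e$ is a polynomial of degree at most $2m+1$. By the linear
independence, $\|T_\e\|\ge c\,\e^{2m+1}$ for some $c>0$. Any limit point of
$T_\e/\|T_\e\|$ as $\e\to0$ is therefore nonzero, nonnegative, and zero on $S$.
This contradicts Lemma 1, and (\ref{low}) follows.
\medskip

{\it The upper bound.} Take $f$ from Lemma 3. We show that its restriction to a
small cube $Q=(-\e,\e)^k\cong\R^k$ is stably $r$-neighborly. The idea of
imposing genericity only on limits of shrinking configurations comes from the
construction of regular maps in \cite{BJJM}.

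Let $V$ be the space of affine functions on $\R^N$, with a fixed norm. Write
$\|\eta\|$ for the uniform $C^{k(2r+1)}$-norm of a function on $Q$. Below, $C$
denotes constants that do not depend on the small number $\e$ or on the
$r$-point set $S\subset Q$.

Let $U_S$ be the space of polynomials of degree at most $r$ that vanish on $S$.
It has codimension $r$ among these polynomials, and its common zero set is $S$.
Choose a basis $q_1,q_2,\dots$ of $U_S$, orthonormal for a fixed scalar
product, and put $F_S=\sum q_i^2$. We claim that there is a linear operator
$\eta\mapsto T_S\eta\in V$, defined on smooth functions with $\|\eta\|<\infty$,
such that
\begin{equation}
\label{int} |T_S\eta|\le C\|\eta\|,\qquad
|\eta(x)-(T_S\eta)(f(x))|\le C\|\eta\|\,|x|\,F_S(x)\quad(x\in Q).
\end{equation}

Put $P_l=\prod_{s\in S}(x_l-s_l)\in U_S$. Let $\Q$ be the space of polynomials
of degree at most $2r$ in each variable. Let $H_S\eta\in\Q$ be obtained by
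Hermite interpolation in each variable $x_l$ at the $2r+1$ roots of $x_lP_l^2$.
By Newton's formula, the coefficients of $H_S\eta$ are at most $C\|\eta\|$, and
\begin{equation}
\label{her} |\eta-H_S\eta|\le C\|\eta\|\sum_l|x_l|P_l^2
\le C\|\eta\|\,|x|\,F_S.
\end{equation}
On polynomials, $H_S$ is reduction modulo $(x_1P_1^2,\dots,x_kP_k^2)$. So the
linear map
\begin{equation}
\label{lin} (v,(c_{lij}))\mapsto
H_S\Bigl(v\circ f+\sum c_{lij}x_lq_iq_j\Bigr)\in\Q,
\qquad v\in V,\ c_{lij}\in\Q,
\end{equation}
depends continuously on the $q_i$ and the $P_l$.

Let $S$ run through a sequence of sets shrinking to $0$. Then $P_l\to x_l^r$,
and along a subsequence the $q_i$ converge. The span of their limits contains
every monomial of degree $r$, since such a monomial is a limit of products
$\prod_{s\in S}(x_{l(s)}-s_{l(s)})\in U_S$. So the limits generate an ideal
$I\supset\m^r$ with $\col I\le r$. By Lemma 3, the limit of the maps
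(\ref{lin}) is surjective. It follows that, for small $\e$, all the maps
(\ref{lin}) have right inverses of norm at most $C$.

Apply such a right inverse to $H_S\eta$, call the result $(v,(c_{lij}))$, and
put $T_S\eta=v$. The function $\eta-v\circ f-\sum c_{lij}x_lq_iq_j$ has norm at
most $C\|\eta\|$ and is annihilated by $H_S$. Applying (\ref{her}) to it, and
using $|q_iq_j|\le F_S$, we get (\ref{int}).

Now let $\tilde f:Q\to\R^N$ be smooth, and put
$\rho v=v\circ\tilde f-v\circ f$. If $\|\tilde f-f\|$ is small enough, then
$\|\rho v\|\le|v|$ and $|T_S\rho v|\le|v|/2$ for all $v$ and all $S$. The
equation
$$v+T_S\rho v=T_SF_S$$
then has a solution with $|v|\le C$. For this solution,
$$v\circ\tilde f-F_S=\bigl(\rho v-(T_S\rho v)\circ f\bigr)
-\bigl(F_S-(T_SF_S)\circ f\bigr).$$
By (\ref{int}), the right-hand side is at most $C|x|F_S$ in absolute value.
Choose $\e$ so small that $C|x|\le1/2$ on $Q$ and $f$ embeds $Q$. Then
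$\frac12F_S\le v\circ\tilde f\le\frac32F_S$, so $v\circ\tilde f$ is nonnegative
and vanishes exactly on $S$. The maps $\tilde f$ allowed here form a
neighborhood of $f$ in the Whitney topology. This proves (\ref{up}).

Finally, take the largest admissible $m$ in (\ref{low}). Then
$r=m^k/k!+O(m^{k-1})$, so the right-hand side of (\ref{low}) is
$2^kr+O(r^{1-1/k})$. \quad $\Box$

\subsection{Proof of Theorem 2.}

Choose the functions as in Lemma 4. The functions (\ref{fun}) other than
$g_0=1$ define a map $M\to\R^N$ with $N=2r(k+1)+q$. It is an embedding, because
$h_j$ and $g_j$ are smooth functions of its coordinates. The affine functions
on $\R^N$ restrict to the elements of $V$.

Given an $r$-point set $S$, put
$$R_j(T)=(1+T^2)^{r-|h_j(S)|}\prod_{c\in h_j(S)}(T-c)^2,\qquad
F=\sum_{j=0}^kg_jR_j(h_j).$$
Every $R_j$ is monic of degree $2r$, so $F\in V$. The function $F$ is
nonnegative, and its zero set is
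$$Z=\{x\in M: h_j(x)\in h_j(S)\mbox{ for all }j\}\supset S.$$
By Lemma 4, with the empty set in place of $S$, the evaluations at the points
of any finite subset of $Z$ are linearly independent on $V$. In particular $Z$
is finite.

Take $q=0$. By this independence, some $v\in V$ equals 0 on $S$ and 1 on
$Z\sm S$. For any finite $X\supset S$ and large $t$, the function $tF+v$
vanishes on $S$ and is positive on $X\sm S$. Hence $\delta_0(M,r)\le(2k+2)r$.

Now take $q=kr$. By Lemma 4 and linear duality, there is $v\in V$ that equals 1
on $Z\sm S$ and has, at each $x\in S$, zero 1-jet and a Hessian that is
positive definite on $K_x$. The Hessian of $F$ at $x\in S$ is
$\sum_jg_jR_j''(h_j)\,dh_j^2$, which is positive semidefinite with kernel
$K_x$. So, for some $t_0$, the function $t_0F+v$ has a nondegenerate local
minimum at each point of $S$. It is then positive on $U\sm S$ for some open
neighborhood $U$ of $Z$.

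Since $h$ is proper, $F\ge c(1+|h|)^{2r}$ outside $U$ for some $c>0$. Also
$|v|\le C(1+|h|)^{2r}$ everywhere. So for large $t\ge t_0$ the function $tF+v$
vanishes on $S$ and is positive on $M\sm S$. Hence $\delta(M,r)\le(3k+2)r$.
\quad $\Box$

\subsection{Proof of Theorem 3.}

Let $2r=2^n$, and put
$$b=\lfloor k/2\rfloor,\qquad c=b-2(n-1),\qquad
a=c-\lfloor2(\log_2k)^2\rfloor.$$
Then $2a-2\ge k-4(\log_2k)^2-4\log_2r-3$, so we may assume that $a\ge1$. By
\S\,5.1, a finitely $r$-neighborly embedding in $\R^N$ gives a $2^n$-regular
map $\hat f:\C^b\to\R^{N+1}\subset\C^l$, where $l=\lceil(N+1)/2\rceil$.

Let $W_i$ be the space of functions $v:G\to\C^b$ of the form
$(-1)^{g_i}\tilde v(g_1,\dots,g_{i-1})$. The group $G$ acts by translations,
and $e(W_i)=V_i^b$. We give $W_i$ the root mean square norm. For
$(v_1,\dots,v_n)\in X=\prod S(W_i)$, put $p(g)=\sum_i3^{-i}v_i(g)$. These are
the nested antipodal configurations of \cite[\S\,4.2]{V}, with variable radii.

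The function $|v_i|^2-1$ lies in the space $W_i'$ of complex functions of
$g_1,\dots,g_{i-1}$ with mean zero, and $e(W_i')=V_1\cdots V_{i-1}$. Consider
the equivariant map
$$(v_1,\dots,v_n)\mapsto\Bigl(|v_1|^2-1,\ \dots,\ |v_n|^2-1,\
\sum_{g\in G}(-1)^{g_n}\hat f(p(g))\Bigr)$$
from $X$ to $W=W_1'\oplus\dots\oplus W_n'\oplus\C^l$, where $G$ acts on $\C^l$
by the character $e_n$.

This map has no zeros. Indeed, suppose that its first $n$ components vanish. If
$g$ and $g'$ first differ in the $i$-th coordinate, then
$$|p(g)-p(g')|\ge2\cdot3^{-i}-2\sum_{j>i}3^{-j}>0.$$
So the points $p(g)$ are distinct, and the last component is nonzero by
regularity.

The class $e(W)$ divides $\theta^{n-1}y^l$. By Lemma 5,
$\theta^{2n-2}y^l\in(V_1^b,\dots,V_n^b)D$. Since $V_1,\dots,V_n$ is a regular
sequence with product $\theta$, this gives $y^l\in(V_1^c,\dots,V_n^c)D$.

It remains to estimate $\nu$ in Lemma 6. The factors of $C$ with $2^j\ge a$ are
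odd, by Lucas's theorem. There are at most $\log_2k$ other factors, since
$a\le k/2$. Each has upper entry less than $k^2$, and hence valuation at most
$2\log_2k$ by Kummer's theorem. So $\nu\le2(\log_2k)^2$ and $c\ge a+\nu$. Lemma
6 now gives $l>\ell$, and therefore
$$N\ge2l-2\ge2\ell\ge(2a-2)(2r-1).\quad\Box$$

{\sc Remark.} Some questions remain open. As $k\to\infty$, our bounds place
$\delta(k,r)/kr$ between $2-o(1)$ and $3+o(1)$. We have found the exact
constant, 2, only for $\delta_0(k,r)$. The upper bound in Theorem 1 concerns
$\R^k$, and we do not know whether closed manifolds have the same asymptotics.
We have not treated the part of Vassiliev's conjecture that concerns $\RP^k$.

\end{document}
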